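\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Clg}{Cl}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Split Fibers and Subgroups of Class Groups}
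\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the theorem of Bilu and Gillibert on class groups in the fibers of a map $\CC\to\PP^1$ to covers of~$\CC$ which ramify in two fibers. We deduce that Nakano's lower bound $r_2+1$ for the $n$-rank of the class group can be raised to $r_2+k$, for any~$k$, in every signature of large enough degree; the required degree does not depend on~$n$. We also give explicit improvements in each degree $d\ge3$, and we obtain infinitely many imaginary quadratic fields with class group of $7$-rank at least~$3$.
\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}

\textsl{All curves below are smooth, projective and geometrically irreducible, and $n>1$, $d>1$ are integers.}

\bigskip

The $n$-rank $\rank_nM$ of a finite abelian group~$M$ is the largest~$r$ such that $(\Z/n)^r$ embeds in~$M$. If~$M$ is a Galois module, $\rank_{\mu_n}M$ is the largest~$r$ such that $\mu_n^r$ embeds in~$M$ equivariantly. We are interested in the following well-known problem.

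\begin{conjecture}
\label{conj}
For a number field~$K$, the numbers $\rank_n\Clg(L)$, where ${[L:K]=d}$, are not bounded.
\end{conjecture}

Genus theory settles the case $n\mid d$. For arbitrary~$n$ and~$d$, with $K=\Q$, the best result is Nakano's theorem of 1985~\cite{Na85}, which sharpens that of Azuhata and Ichimura~\cite{AI84}: in each signature $(r_1,r_2)$ there are infinitely many fields with
\begin{equation}
\label{enakano}
\rank_n\Clg(L)\ge r_2+1.
\end{equation}
Levin~\cite{Le07} obtained the bound $\lfloor (d+1)/2\rfloor+d/(n-1)-n$, which is better when ${d\ge n^2}$. For general~$n$, inequality~\eqref{enakano} has been improved in a few small degrees. Yamamoto~\cite{Ya70} reached rank~$4$ for imaginary biquadratic fields, and Nakano~\cite{Na86} rank~$2$ for cyclic cubic fields. For~$n$ prime to~$6$, J.~and P.~Gillibert~\cite{GG21} reached rank $d-1$ in the signatures $(4,0)$, $(6,0)$, $(0,3)$, $(0,4)$ and $(0,6)$. The survey~\cite{GL20} describes the rest of the history.

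The geometric source of such results was isolated in \cite{Le07,GL12,BG18}. We write $u_L$ for the rank of the unit group of a number field~$L$.

\begin{theorem}[Bilu and Gillibert {\cite[Theorems~1.3 and~1.4]{BG18}}]
\label{thbg}
Let~$\CC$ be a curve over a number field~$K$, with Jacobian~$J$. Suppose that some $K$-morphism $\CC\to\PP^1$ of degree~$d$ is totally ramified above a $K$-rational point. Then each of the inequalities
\begin{align}
\label{ebga}
\rank_n\Clg(L)&\ge\rank_{\mu_n}J[n]+\rank_n\Clg(K),\\
\label{ebgb}
\rank_n\Clg(L)&\ge\rank_nJ(K)[n]-u_L+u_K+\rank_n\Clg(K)
\end{align}
holds for infinitely many extensions $L/K$ of degree~$d$.
\end{theorem}

Our starting point is that $J[n]$ may be replaced here by a larger module. After a homography, the morphism is a function $t\in K(\CC)$ totally ramified above~$1$; we are still free to choose which two fibers lie above~$0$ and~$\infty$. Let $\Sigma\subset\CC(\bar K)$ be the set of zeros and poles of~$t$, and put
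$$
M_n(t)=\bigl\{g\in\bar K(\CC)^\times:\ n\mid\ord_Pg\ \text{ for all }P\notin\Sigma\bigr\}\big/\,t^{\Z}\,\bar K(\CC)^{\times n}.
$$
This is a finite module over $G_K=\Gal(\bar K/K)$. If~$t$ has a simple zero, which can always be arranged, then $M_n(t)$ contains $J[n]$: send the class of a divisor~$D$ to a function with divisor~$nD$. Thus the following statement contains Theorem~\ref{thbg}.

\begin{theorem}
\label{thmain}
Let~$\CC$ be a curve over a number field~$K$, and let $t\in K(\CC)$ be a function of degree~$d$, totally ramified above~$1$. Then each of the inequalities
\begin{align}
\label{emaina}
\rank_n\Clg(L)&\ge\rank_{\mu_n}M_n(t)+\rank_n\Clg(K),\\
\label{emainb}
\rank_n\Clg(L)&\ge\rank_nM_n(t)^{G_K}-u_L+u_K+\rank_n\Clg(K)
\end{align}
holds for infinitely many extensions $L/K$ of degree~$d$. Moreover, fix a non-empty open interval $I_v\subset(0,\infty)$ for each real place~$v$ of~$K$. Then in~\eqref{emainb} one can take $L=K(P)$, where $t(P)$ belongs to~$K$ and its image at~$v$ lies in~$I_v$ for all real~$v$.
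\end{theorem}

The proof is a reduction to Theorem~\ref{thbg} by a cyclic base change. This device occurs, for Galois covers $\PP^1\to\PP^1$, in \cite[Section~2]{GG21}. The benefit is that $M_n(t)$ can be large even when~$\CC$ has genus~$0$ or~$1$, provided the two fibers have many components. Most of our work goes into producing such fibers. Our principal result is that the constant~$1$ in~\eqref{enakano} can be replaced by a quantity which tends to infinity with the degree, uniformly in~$n$.

\begin{theorem}
\label{thlarge}
For each $k\ge1$ there is an integer $d_0(k)$ such that the following holds for all $d\ge d_0(k)$ and all $n>1$.
\begin{enumerate}
\item If $r_1+2r_2=d$, then infinitely many number fields~$L$ of signature $(r_1,r_2)$ satisfy
$$
\rank_n\Clg(L)\ge r_2+k.
$$
\item If~$K$ is a number field containing~$\mu_n$, then infinitely many extensions $L/K$ of degree~$d$ satisfy
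$$
\rank_n\Clg(L)\ge d+k-1+\rank_n\Clg(K).
$$
\end{enumerate}
\end{theorem}

For instance, every finite abelian group with~$k$ generators embeds in the class groups of infinitely many totally real fields of any given degree $d\ge d_0(k)$. Nakano's theorem gives this for cyclic groups. The second assertion should be compared with \cite[Theorem~5.3]{BG18}, which has $d-1$ in place of $d+k-1$, for~$n$ a prime not dividing~$d$.

Explicit values of~$k$ are available in all degrees.

\begin{theorem}
\label{thexplicit}
Let $d\ge3$. Put $k=d-1$ if $d\le10$ or $d=12$, and $k=4$ otherwise. Then, for all $n>1$, assertion~2 of Theorem~\ref{thlarge} holds, and assertion~1 holds for $r_2=0$ and for $r_2=\lfloor d/2\rfloor$.
\end{theorem}

The table compares the resulting $n$-ranks over~$\Q$ with those recorded for general~$n$ in \cite{GL20,GG21}.
$$
\begin{array}{l|cccccccccc}
d&3&4&5&6&7&8&9&10&11&12\\ \hline
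\text{earlier bound}&2&4&3&5&4&7&5&6&6&11\\
\text{Theorem~\ref{thexplicit}}&3&5&6&8&9&11&12&14&9&17
\end{array}
$$

For $d=2$, infinite families of $n$-rank at least~$2$ exist for every~$n$ by~\cite{Ya70}; Mestre~\cite{Me83} gave others for $n=5$ and $n=7$, using elliptic curves. The $3$-rank~$5$ is reached in~\cite{LYW21} and the $5$-rank~$3$ in~\cite{Me92}. For primes $n\ge7$, no infinite family of $n$-rank greater than~$2$ seems to have been known, although individual fields of $7$-rank~$4$ have been computed~\cite{BJSR24}.

\begin{theorem}
\label{thquad}
Let $n=7$ or $n=9$. For large~$X$ there are $\gg X^{1/(2n)}/(\log X)^2$ imaginary quadratic fields with discriminant less than~$X$ in absolute value whose class group contains~$(\Z/n)^3$.
\end{theorem}

\begin{remark}
These results fall short of Conjecture~\ref{conj}: for fixed~$n$ and~$d$ our bounds are finite. We also give no estimate for $d_0(k)$. When~$n$ is fixed and~$d$ is very large, Levin's bound remains better than ours; the point of Theorem~\ref{thlarge} is that~$n$ is unrestricted.
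\end{remark}

Theorem~\ref{thlarge} rests on the following Diophantine statement.

\begin{theorem}
\label{thpoly}
Let $m\ge2$. For every sufficiently large~$d$ there is a polynomial $f\in\Q[x]$ of degree~$d$ such that:
\begin{enumerate}
\item $f$ has~$d$ distinct rational roots;
\item $f-1$ has at least~$m$ distinct rational roots;
\item $f$ has $d-1$ distinct critical values.
\end{enumerate}
\end{theorem}

\paragraph*{Plan of the article}
Theorem~\ref{thmain} is proved in Section~\ref{stwo}. Section~\ref{spoly}, which is independent of it, contains the proof of Theorem~\ref{thpoly}. Theorems~\ref{thlarge},~\ref{thexplicit} and~\ref{thquad} are deduced in Section~\ref{sappl}.

\section{Covers Ramified in Two Fibers}
\label{stwo}

In this section $K$, $\CC$ and~$t$ are as in Theorem~\ref{thmain}. We denote by~$A$ the unique point with $t(A)=1$; it is $K$-rational. Two consequences of the theory of elementary divisors will be used without comment: $\rank_n((\Z/n)^u\oplus M)=u+\rank_nM$, and the quotient of $(\Z/n)^r$ by a cyclic subgroup has $n$-rank at least $r-1$.

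\subsection{The auxiliary curve}

Let~$N$ be~$n$ times the least common multiple of the numbers $|\ord_Pt|$, $P\in\Sigma$.

\begin{lemma}[``Abhyankar's lemma'']
\label{lbase}
The equation $s^N=t$ defines a curve~$\CC'$ over~$K$, of degree~$N$ over~$\CC$. The function $s:\CC'\to\PP^1$ has degree~$d$ and is totally ramified above~$1$. If~$J'$ is the Jacobian of~$\CC'$, then $M_n(t)$ embeds in $J'[n]$ as a $G_K$-module.
\end{lemma}

\begin{proof}
If $t=h^p$ with $h\in\bar K(\CC)$ and~$p$ prime, then~$h$ takes each $p$-th root of unity as a value, so that $t^{-1}(1)$ has at least~$p$ points. This is not the case. Hence $\bar K(\CC)(s)$ is a cyclic extension of $\bar K(\CC)$ of degree~$N$, and~$\CC'$ is geometrically irreducible. On~$\CC'$ the function~$t$ has degree~$dN$, so~$s$ has degree~$d$. The~$N$ points above~$A$ are distinguished by the values of~$s$, so $s^{-1}(1)$ is a single point.

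Above $P\in\Sigma$ the ramification index of $\CC'\to\CC$ is $N/|\ord_Pt|$, a multiple of~$n$. Therefore, if~$g$ represents an element of $M_n(t)$, its divisor on~$\CC'$ has the form~$nD$. The rule $g\mapsto[D]$ defines a $G_K$-homomorphism $M_n(t)\to J'[n]$, because $t=(s^{N/n})^n$. If $[D]=0$, then~$g$ is an $n$-th power in $\bar K(\CC')$. By Kummer theory this forces $g\in t^\Z\bar K(\CC)^{\times n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmain}}

Inequality~\eqref{emaina} follows from Lemma~\ref{lbase} and from~\eqref{ebga}, applied to $s:\CC'\to\PP^1$. Likewise~\eqref{emainb} follows from~\eqref{ebgb}. Since we need to control the real places, we go through the Kummer-theoretic argument of \cite{GL12,BG18} in this case.

For a number field~$L$, with group of roots of unity $\mu(L)$, let $S_L$ be the group of those elements of~$L^\times$ all of whose valuations are divisible by~$n$. Put $V_L=S_L/\mu(L)L^{\times n}$. The exact sequence
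$$
0\longrightarrow(\Z/n)^{u_L}\longrightarrow V_L\longrightarrow\Clg(L)[n]\longrightarrow0
$$
splits, because $\Z/n$ is an injective module over itself. Hence
\begin{equation}
\label{eV}
\rank_nV_L=u_L+\rank_n\Clg(L).
\end{equation}

Let $r=\rank_nM_n(t)^{G_K}$, and let $A'\in\CC'(K)$ be the point with $s(A')=1$. By Lemma~\ref{lbase}, the group $J'(K)$ contains $(\Z/n)^r$. As~$\CC'$ has a rational point, we can represent a basis of this subgroup by $K$-rational divisors $D_1,\dots,D_r$ avoiding~$A'$. Choose $g_i\in K(\CC')$ with $\dv g_i=nD_i$ and $g_i(A')=1$. Adjoining $n$-th roots of the~$g_i$ gives a geometrically irreducible \'etale cover $\CC''\to\CC'$ of degree~$n^r$.

Let $P'\in\CC'(\bar K)$ be a point outside the supports of the~$D_i$, with $\sigma=s(P')\in K$, and put $L=K(P')$. By the Chevalley-Weil theorem \cite[Theorem~1.8]{BG18}, there is a finite set~$S$ of finite places of~$K$, independent of~$P'$, such that~$n$ divides the valuation of $g_i(P')$ at each finite place of~$L$ not above~$S$. Next, since~$A'$ is the only point above~$1$, the characteristic polynomial of~$g_i$ over $K(s)$ is regular at $s=1$ and specializes there to $(X-1)^d$. So, if~$\sigma$ is close enough to~$1$ at the places of~$S$, then $g_i(P')$ is a unit at all places above~$S$. In that case $g_i(P')\in S_L$ for all~$i$.

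Let~$F$ be a finite extension of~$K$ containing all roots of unity of degree at most~$d$ over~$K$, and all $n$-th roots of all elements of~$S_K$. The $\sigma\in K$ for which the fiber of $\CC''\to\PP^1$ is reducible over~$F$ form a thin set. The complement of a thin set is dense in any finite product of completions of~$K$ (see \cite[Section~3]{BG18}). We may therefore choose~$\sigma$ close to~$1$ at the places of~$S$, with $\sigma^N\in I_v$ for all real~$v$, and such that
$$
\bigl[FL\bigl(g_1(P')^{1/n},\dots,g_r(P')^{1/n}\bigr):F\bigr]=dn^r.
$$
Then $[L:K]=d$ and $L\cap F=K$; in particular $\mu(L)=\mu(K)$. The map $V_K\to V_L$ is injective, since an $n$-th root of an element of~$S_K$ which lies in~$L$ must lie in $L\cap F$. The map $V_L\to(FL)^\times/(FL)^{\times n}$ kills~$V_K$, while the images of the $g_i(P')$ generate a copy of $(\Z/n)^r$. Consequently~$V_L$ contains $V_K\oplus(\Z/n)^r$, and~\eqref{emainb} follows from~\eqref{eV}.

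If $P\in\CC(\bar K)$ is the image of~$P'$, then $L=K(P)$ and $t(P)=\sigma^N$. Finally, by enlarging~$F$ we can exclude any finite list of fields~$L$, so there are infinitely many of them. \qed

\section{Split Polynomials with Many Rational Points in a Second Fiber}
\label{spoly}

This section is devoted to Theorem~\ref{thpoly}. We shall fix rational numbers $b_1,\dots,b_m$ and look for distinct $a_1,\dots,a_d$ such that $\prod_i(b_j-a_i)$ does not depend on~$j$. If exponents~$\pm1$ are allowed in the product, a short identity solves this problem (Lemma~\ref{lsigned}). The difficulty is to remove the negative exponents without creating multiple roots. For this we use a finite configuration in the plane whose projections in~$m$ directions all coincide.

Choose pairwise non-proportional primitive vectors $\omega_j=(\alpha_j,\beta_j)\in\Z^2$, $1\le j\le m$, with the same squared length~$\Delta\ge 5$. For instance, let~$\Delta$ be a product of many distinct primes $p\equiv1\pmod4$, and form Gaussian integers by multiplying together one prime factor of each~$p$. Note that $\alpha_j\ne0$. We put
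$$
\Lambda_j(p,q)=\alpha_jp+\beta_jq,\qquad h_j=(-\beta_j,\alpha_j),\qquad b_j=-\beta_j/\alpha_j.
$$
For $a\in\Z$, the integral points of the line $\Lambda_j=a$ are
\begin{equation}
\label{eline}
\frac a\Delta\,\omega_j+(\theta+\nu)h_j\qquad(\nu\in\Z),
\end{equation}
where $\theta=\theta(j,a)$ is a real number with $|\theta|\le1/2$.

\subsection{Configurations with equal projections}

A finitely supported function $\mu:\Z^2\to\R$ is called \textsl{balanced} if, for each $a\in\Z$, the sum $\sum_{\Lambda_j(z)=a}\mu(z)$ is independent of~$j$.

\begin{lemma}[``Main Lemma'']
\label{lbalanced}
For each $z_0\in\Z^2$ there is a balanced function $\mu:\Z^2\to\Z_{\ge0}$ with $\mu(z_0)>0$.
\end{lemma}

\begin{proof}
We consider tuples $\varphi=(\varphi_1,\dots,\varphi_m)$ of functions $\Z\to\R$ with $\varphi_1+\dots+\varphi_m=0$. For such a tuple, put
$$
\psi_\varphi(z)=\sum_{j=1}^m\varphi_j(\Lambda_j(z)),\qquad\|\varphi\|_T=\max\{|\varphi_j(a)|:1\le j\le m,\ |a|\le T\}.
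$$
Let~$B_R$ be the set of $z\in\Z^2$ of Euclidean length at most~$R$, and let $T_0=\Delta^2$.

\paragraph*{Claim 1}
There are constants $C$ and~$E$, depending only on the~$\omega_j$, such that $\psi_\varphi\ge0$ on~$B_R$ implies
\begin{equation}
\label{egrowth}
\|\varphi\|_T\le CT^E\|\varphi\|_{T_0}\qquad(T_0\le T\le R).
\end{equation}

Indeed, let $T_0\le|a|\le R$, fix~$j$, and let~$z$ be the point~\eqref{eline} with $\nu=0$. Then $|z|^2\le a^2/\Delta+\Delta/4\le a^2$, so $z\in B_R$. For $i\ne j$, the integer $\Lambda_i(\omega_j)$ is at most $\Delta-1$ in absolute value, and $|\Lambda_i(h_j)|\le\Delta$. Hence
$$
|\Lambda_i(z)|\le\Bigl(1-\frac1\Delta\Bigr)|a|+\frac\Delta2\le\rho|a|,\qquad\text{where }\rho=1-\frac1{2\Delta}.
$$
From $\psi_\varphi(z)\ge0$ we get $\varphi_j(a)\ge-(m-1)\|\varphi\|_{\rho|a|}$. This holds for all~$j$, and the $\varphi_j(a)$ add up to zero, so $|\varphi_j(a)|\le m^2\|\varphi\|_{\rho|a|}$. Thus $\|\varphi\|_T\le m^2\|\varphi\|_{\max\{T_0,\rho T\}}$, and~\eqref{egrowth} follows by iteration.

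\paragraph*{Claim 2}
If $\psi_\varphi\ge0$ on all of~$\Z^2$, then $\psi_\varphi=0$.

\medskip

By Claim~1, the~$\varphi_j$ have polynomial growth. By~\eqref{eline} and Poisson summation, for $Y\ge1$ we have
$$
\sum_{\Lambda_j(z)=a}e^{-\pi|z|^2/Y^2}=e^{-\pi a^2/(\Delta Y^2)}\sum_{\nu\in\Z}e^{-\pi\Delta(\theta+\nu)^2/Y^2}
=\frac Y{\sqrt\Delta}\,e^{-\pi a^2/(\Delta Y^2)}\Bigl(1+O\bigl(e^{-\pi Y^2/\Delta}\bigr)\Bigr),
$$
uniformly in~$j$ and~$a$. Multiply by $\varphi_j(a)$ and sum over~$j$ and~$a$. The main terms do not depend on~$j$, so they cancel, and we are left with
$$
\sum_{z\in\Z^2}\psi_\varphi(z)e^{-\pi|z|^2/Y^2}=O\bigl(Y^{E+2}e^{-\pi Y^2/\Delta}\bigr).
$$
The right-hand side tends to~$0$ as $Y\to\infty$, and all terms on the left are non-negative. This proves Claim~2.

\medskip

Now suppose that the lemma is false. A system of linear equations and inequalities over~$\Q$ with a real solution has a rational one. So, for each large~$R$, there is no real balanced $\mu\ge0$ supported on~$B_R$ with $\mu(z_0)=1$. By Farkas' lemma there is a tuple~$\varphi^R$ with
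$$
\psi_{\varphi^R}\ge0\ \text{ on }B_R,\qquad\psi_{\varphi^R}(z_0)>0.
$$
Let~$\NN$ be the vector space of tuples with $\psi_\varphi=0$ on~$\Z^2$. Denote by~$\bar\varphi$ the restriction of~$\varphi$ to the integers of $[-T_0,T_0]$, viewed as a vector in a finite-dimensional Euclidean space, and by~$\bar\NN$ the image of~$\NN$ there. Subtracting from~$\varphi^R$ an element of~$\NN$ does not change $\psi_{\varphi^R}$, so we may assume that $\bar\varphi^R$ is orthogonal to~$\bar\NN$. For large~$R$ we have $\bar\varphi^R\ne0$, since otherwise~\eqref{egrowth} would give $\psi_{\varphi^R}(z_0)=0$. We normalize so that $\|\varphi^R\|_{T_0}=1$.

By~\eqref{egrowth}, some sequence of the~$\varphi^R$, with $R\to\infty$, converges pointwise to a tuple~$\varphi$. We have $\psi_\varphi\ge0$ on~$\Z^2$, so $\varphi\in\NN$ by Claim~2. But~$\bar\varphi$ is non-zero and orthogonal to~$\bar\NN$, a contradiction.
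\end{proof}

It will be convenient to have a configuration without symmetries.

\begin{lemma}
\label{lrigid}
There is a sequence $z_1,\dots,z_M\in\Z^2$, with $z_1$ and~$z_2$ linearly independent, such that:
\begin{enumerate}
\item the multiset $\{\Lambda_j(z_1),\dots,\Lambda_j(z_M)\}$ does not depend on~$j$;
\item the identity is the only element of $\GL_2(\Q)$ preserving the multiset $\{z_1,\dots,z_M\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$\tau$ be the convolution of the~$m$ functions $\delta_0-\delta_{h_j}$. (This is the ``switching component'' of discrete tomography; see~\cite{HT01}.) It is non-zero, and its sum along every line $\Lambda_j=a$ vanishes. Choose two translates $\tau_1,\tau_2$ of~$\tau$ whose supports have linearly independent centroids. Adding up functions given by Lemma~\ref{lbalanced}, we find a balanced $\mu_0:\Z^2\to\Z_{\ge0}$ which is positive on both supports. For small $\eps_1,\eps_2\in\Q$, the function
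$$
\mu=\mu_0+\eps_1\tau_1+\eps_2\tau_2
$$
is balanced, non-negative, and has the same support as~$\mu_0$.

This support spans~$\Q^2$, so only finitely many $g\in\GL_2(\Q)$ preserve it. If such a~$g$ preserves~$\mu$ for all $(\eps_1,\eps_2)$, then it preserves~$\tau_1$ and~$\tau_2$, hence fixes both centroids, and $g=1$. So each $g\ne1$ preserves~$\mu$ only for $(\eps_1,\eps_2)$ in a proper affine subspace. We choose $(\eps_1,\eps_2)$ outside these subspaces and clear denominators in~$\mu$. Then we list each $z\in\Z^2$ exactly $\mu(z)$ times, starting with two independent vectors.
\end{proof}

\subsection{Multiplicative identities}

Let~$F$ be a field of rational functions over~$\Q$. A vector $z=(p,q)\in F^2$ is called \textsl{admissible} if $q\ne0$ and its \textsl{slope} $a=p/q$ is not in~$\Q$. Then
\begin{equation}
\label{eslope}
\Lambda_j(z)=\alpha_jq(a-b_j)\ne0,
\end{equation}
and we denote by $[z]$ the class of $(\Lambda_1(z),\dots,\Lambda_m(z))$ in the group $(F^\times)^m/F^\times$. This class does not change when~$z$ is multiplied by a scalar.

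We shall use the following consequence of unique factorization.
\begin{itemize}
\item[$(*)$] Fix algebraically independent elements of~$F$. A vector whose two coordinates are linearly independent $\Q$-linear forms in these elements is admissible. Two such vectors have the same slope only if one is a rational multiple of the other.
\end{itemize}

\begin{lemma}[``Signed interpolation'']
\label{lsigned}
Let $\lambda_j$ and $u_{ij}$, where $1\le i,j\le m$ and $i\ne j$, be indeterminates. For each~$j$ and each non-empty subset~$S$ of $\{1,\dots,m\}\smallsetminus\{j\}$, put
$$
y_{j,S}=\lambda_jh_j+\sum_{i\in S}u_{ij}h_i.
$$
These vectors are admissible and have pairwise distinct slopes. The product $\prod_{j,S}[y_{j,S}]^{(-1)^{|S|}}$ is the class of $(\kappa_1\lambda_1,\dots,\kappa_m\lambda_m)$, for some non-zero $\kappa_1,\dots,\kappa_m\in\Q(u)$.
\end{lemma}

\begin{proof}
The first assertion follows from~$(*)$. Fix~$j$, and put $y_{j,\varnothing}=\lambda_jh_j$. If $i\ne j$, then adding~$i$ to~$S$ does not change $\Lambda_i(y_{j,S})$, because $\Lambda_i(h_i)=0$. Hence the alternating product of the $\Lambda_i(y_{j,S})$ over all~$S$, including~$\varnothing$, equals~$1$. In other words,
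$$
\prod_{S\ne\varnothing}\Lambda_i(y_{j,S})^{(-1)^{|S|}}=\frac1{\lambda_j\Lambda_i(h_j)}\qquad(i\ne j).
$$
On the other hand, $\Lambda_j(y_{j,S})\in\Q(u)^\times$ for $S\ne\varnothing$. After multiplying all coordinates by~$\lambda_j$, we see that $\prod_{S\ne\varnothing}[y_{j,S}]^{(-1)^{|S|}}$ is represented by a tuple whose $j$-th entry is in $\lambda_j\Q(u)^\times$ and whose other entries are in~$\Q^\times$. It remains to take the product over~$j$.
\end{proof}

\begin{lemma}[``Inversion'']
\label{linverse}
Let $z\in F^2$ be admissible. After adjoining finitely many indeterminates to~$F$, one can write $[z]^{-1}$ as a product of classes of admissible vectors whose slopes are pairwise distinct and do not belong to~$F$.
\end{lemma}

\begin{proof}
Let~$Z$ be the $2\times M$ matrix whose columns are the vectors $z_1,\dots,z_M$ of Lemma~\ref{lrigid}. Let~$\ZZ$ be the set of distinct matrices obtained by permuting its columns. Adjoin indeterminates $\xi_0,\xi_3,\dots,\xi_M$ to~$F$, and define $\xi_1,\xi_2$ by
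$$
Z\xi=\xi_0z,\qquad\xi=(\xi_1,\dots,\xi_M)^{\mathrm T}.
$$
Write $z=(p,q)$. The field $\Q(\xi_1,\dots,\xi_M)$ contains the~$M$ algebraically independent elements $p/q,\ \xi_0q,\ \xi_3,\dots,\xi_M$. So $\xi_1,\dots,\xi_M$ are algebraically independent over~$\Q$. By~$(*)$ and the second property in Lemma~\ref{lrigid}, the vectors $Z'\xi$, for $Z'\in\ZZ$, are admissible and have pairwise distinct slopes.

Suppose that the slope~$a'$ of $Z'\xi$ belongs to~$F$, where $Z'=(z_1',\dots,z_M')$. Let~$g$ be the rational $2\times2$ matrix with $gz_1=z_1'$ and $gz_2=z_2'$. Then
$$
Z'\xi=\xi_0\,gz+\sum_{i\ge3}\xi_i(z_i'-gz_i).
$$
The form $(p',q')\mapsto p'-a'q'$ kills this vector, hence it kills each of the rational vectors $z_i'-gz_i$. Since $a'\notin\Q$, these vectors vanish. Thus $Z'=gZ$, and Lemma~\ref{lrigid} gives $g=1$ and $Z'=Z$.

Finally, let~$\mathcal M$ be the set of distinct rearrangements of $(\Lambda_j(z_1),\dots,\Lambda_j(z_M))$. It does not depend on~$j$, by the first property in Lemma~\ref{lrigid}. Applying~$\Lambda_j$ to the columns defines a map $\ZZ\to\mathcal M$ which commutes with the transitive actions of the symmetric group~$\mathfrak S_M$. All its fibers therefore have $|\ZZ|/|\mathcal M|$ elements, and
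$$
\prod_{Z'\in\ZZ}\Lambda_j(Z'\xi)=\prod_{(e_1,\dots,e_M)\in\mathcal M}(e_1\xi_1+\dots+e_M\xi_M)^{|\ZZ|/|\mathcal M|}
$$
is independent of~$j$. This means that $\prod_{Z'\in\ZZ}[Z'\xi]=1$. As $[Z\xi]=[z]$, we obtain $[z]^{-1}=\prod_{Z'\ne Z}[Z'\xi]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thpoly}}

In the product of Lemma~\ref{lsigned}, replace the factors with exponent~$-1$ one after another by means of Lemma~\ref{linverse}, with new indeterminates each time. We obtain a field $F=\Q(\lambda_1,\dots,\lambda_m,\mathbf u)$, where~$\mathbf u$ consists of the~$u_{ij}$ and all the new indeterminates. We also obtain admissible vectors in~$F^2$ with distinct slopes $a_1,\dots,a_D$, the product of whose classes is the class of $(\kappa_j\lambda_j)_j$. The number~$D$ depends only on~$m$ and the choices made so far.

Put $c_j=\alpha_j^{-D}\kappa_j\lambda_j$. Then $F=\Q(c_1,\dots,c_m,\mathbf u)$, and these generators are algebraically independent. By~\eqref{eslope}, a suitable $F^\times$-multiple~$f_2$ of $\prod_{i=1}^D(x-a_i)$ satisfies
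$$
f_2(b_j)=c_j\qquad(1\le j\le m).
$$

Now let $d\ge D+m+3$, put $e=d-D$, and let $f_1=\theta_0(x-\theta_1)\cdots(x-\theta_e)$, with new indeterminates~$\theta_i$. The coefficients of~$f_1$ are algebraically independent over $\Q(\mathbf u)$. Write
$$
f_1=f_0+\Pi g,\qquad\Pi=\prod_{j=1}^m(x-b_j),\qquad\deg f_0<m,\qquad\deg g=e-m\ge3.
$$
The~$m$ values $f_1(b_j)$, together with the coefficients of~$g$, are obtained from the coefficients of~$f_1$ by an invertible linear substitution. Hence we can embed~$F$ in $\Q(\theta,\mathbf u)$ by $c_j\mapsto1/f_1(b_j)$. With this identification $f_0\in F[x]$, and the coefficients of~$g$ are algebraically independent over~$F$. The polynomial
$$
f=f_1f_2=f_0f_2+hg,\qquad h=\Pi f_2\in F[x],
$$
has degree~$d$, splits into linear factors over $\Q(\theta,\mathbf u)$, and satisfies $f(b_j)=1$ for all~$j$.

We claim that~$f$ has $d-1$ distinct non-zero critical values. To see this, let~$g$ range over the affine space of polynomials over~$\bar F$ of degree at most $e-m$. The polynomial~$h$ is separable, because the~$a_i$ are distinct and not in~$\Q$. So, for each root~$x_0$ of~$h$, the condition $f'(x_0)=0$ defines a hyperplane. If $x_0\ne x_1$ are not roots of~$h$, then Hermite interpolation shows that the conditions
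$$
f'(x_0)=f(x_0)=0,\qquad f'(x_0)=f''(x_0)=0,\qquad f'(x_0)=f'(x_1)=f(x_0)-f(x_1)=0
$$
define affine subspaces of codimension $2$, $2$ and~$3$ respectively. As~$x_0$ and~$x_1$ vary, all these subspaces stay inside a proper closed subset defined over~$\bar F$. Our~$g$ is generic over~$F$, so it lies outside this subset, and the claim follows. In particular, the roots of~$f$ are distinct.

The properties just established are expressed by the non-vanishing of finitely many elements of $\Q(\theta,\mathbf u)$. Specializing~$\theta$ and~$\mathbf u$ to rational numbers outside a suitable hypersurface, we obtain the required polynomial. \qed

\section{Applications and examples}
\label{sappl}

\subsection{Polynomials: proof of Theorem~\ref{thlarge}}

\begin{proposition}
\label{ppoly}
Let $f\in\Q[x]$ be a polynomial of degree~$d$ with~$d$ distinct rational roots. Suppose that $f-1$ has at least $k+1$ distinct monic irreducible factors in~$\Q[x]$. Then assertion~2 of Theorem~\ref{thlarge} holds for these~$d$ and~$k$, and for all~$n$. Assertion~1 holds for $r_2=0$ and for $r_2=\lfloor d/2\rfloor$. It holds for all signatures if~$f$ has $d-1$ distinct critical values.
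\end{proposition}

\begin{proof}
We apply Theorem~\ref{thmain} to $\CC=\PP^1$ and $t=f/(f-1)$. This function has degree~$d$, and~$\infty$ is the only zero of $t-1=1/(f-1)$. The set~$\Sigma$ consists of the roots of $f(f-1)$.

Fix a root~$a$ of~$f$. For each monic irreducible factor $g\ne x-a$ of $f(f-1)$, the function $g/(x-a)^{\deg g}$ is defined over~$\Q$ and has its zeros and poles in~$\Sigma$. There are at least $d+k$ such functions. Their zeros are simple and disjoint, so they are independent over $\Z/n$ modulo $n$-th powers in $\bar\Q(x)$. Passing to the quotient by~$t$, we find
$$
\rank_nM_n(t)^{G_K}\ge d+k-1
$$
for every number field~$K$. If $\mu_n\subset K$, the left-hand side equals $\rank_{\mu_n}M_n(t)$, and assertion~2 follows from~\eqref{emaina}.

Now take $K=\Q$. Let $c\notin[0,1]$ be a real number which is not a critical value of~$f$, and suppose that $f-c$ has~$r_1$ real roots and~$r_2$ pairs of non-real roots. Let~$I_\infty$ be a small interval around the positive number $c/(c-1)$. The fields given by Theorem~\ref{thmain} then have signature $(r_1,r_2)$, and~\eqref{emainb} reads
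$$
\rank_n\Clg(L)\ge(d+k-1)-(r_1+r_2-1)=r_2+k.
$$

It remains to see which signatures occur. For small $c<0$ we get $r_2=0$. For large~$|c|$ and a suitable sign of~$c$ we get $r_2=\lfloor d/2\rfloor$. Finally, suppose that the critical values are distinct. The critical points are real and simple by Rolle's theorem, and the negative critical values are local minima. So, as~$c$ decreases from~$0$ to~$-\infty$, the number~$r_1$ drops by exactly~$2$ at each of them. It starts at~$d$ and ends at a value at most~$2$. Together with the case $r_2=\lfloor d/2\rfloor$, this gives all signatures.
\end{proof}

Theorem~\ref{thlarge} follows from Proposition~\ref{ppoly} and Theorem~\ref{thpoly} with $m=k+1$. Note that the polynomial~$f$ does not depend on~$n$. \qed

\subsection{The Prouhet-Tarry-Escott problem: proof of Theorem~\ref{thexplicit}}

An \textsl{ideal solution of size~$d$} of the Prouhet-Tarry-Escott problem is a pair of different collections $\mathcal A,\mathcal B$ of~$d$ integers with the same sums of $i$-th powers for $1\le i\le d-1$. Equivalently, $\prod_{a\in\mathcal A}(x-a)-\prod_{b\in\mathcal B}(x-b)$ is a non-zero constant~$c$. If the entries are distinct, then $f=c^{-1}\prod_{a\in\mathcal A}(x-a)$ satisfies the hypothesis of Proposition~\ref{ppoly} with $k=d-1$. Here are such solutions for $3\le d\le10$ and $d=12$. For the large ones, and for the history, see~\cite{BLP03}.
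$$
\begin{array}{r|l|l}
d&\mathcal A&\mathcal B\\ \hline
3&0,4,5&1,2,6\\
4&0,4,7,11&1,2,9,10\\
5&-23,-19,-1,3,15&-25,-13,-9,9,13\\
6&\pm1,\pm11,\pm12&\pm4,\pm9,\pm13\\
7&-51,-33,-24,7,13,38,50&-\mathcal A\\
8&\pm2,\pm16,\pm21,\pm25&\pm5,\pm14,\pm23,\pm24\\
9&-98,-82,-58,-34,13,16,69,75,99&-\mathcal A\\
10&\pm99,\pm100,\pm188,\pm301,\pm313&\pm71,\pm131,\pm180,\pm307,\pm308\\
12&\pm22,\pm61,\pm86,\pm127,\pm140,\pm151&\pm35,\pm47,\pm94,\pm121,\pm146,\pm148
\end{array}
$$

Now let $d\ge11$, and put $B=\{\pm9,\pm13\}$. Each of the following polynomials is constant on~$B$:
\begin{align*}
&(x^2-\alpha^2)(x^2-\beta^2),&&\text{where }\alpha^2+\beta^2=250;\\
&(x^2-\alpha^2)(x^2-\beta^2)\bigl(x^2-(\alpha+\beta)^2\bigr),&&\text{where }\alpha^2+\alpha\beta+\beta^2=133;\\
&(x+23)(x+19)(x+1)(x-3)(x-15).
\end{align*}
Indeed, the first differs by a constant from $(x^2-81)(x^2-169)$, the second differs by a constant from $x^2(x^2-133)^2$, and the third equals $-322560$ on~$B$. The two conics contain the points $(9,13)$ and $(4,9)$ respectively, so each has infinitely many rational points. Hence the polynomials of degree~$4$ and~$6$ can be chosen with distinct rational roots, avoiding any given finite set.

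Write~$d$ as a sum of terms equal to~$4$ or~$6$ and at most one term equal to~$5$. Multiplying the corresponding polynomials and rescaling, we obtain~$f$ of degree~$d$, with~$d$ distinct rational roots and with $f=1$ on~$B$. The roots of~$f'$ are simple, so those of $f-1$ have multiplicity at most~$2$. Since $d>8$, the polynomial $f-1$ has a root outside~$B$, and hence at least five irreducible factors. Proposition~\ref{ppoly} applies with $k=4$. \qed

\subsection{Elliptic curves: proof of Theorem~\ref{thquad}}

In genus~$1$, a rational point in~$\Sigma$ contributes to $M_n(t)^{G_K}$ as soon as it is divisible by~$n$ in the Mordell-Weil group. This can be arranged whenever the rank is positive.

\begin{proposition}
\label{pell}
Let~$E$ be an elliptic curve over~$\Q$ with a rational point~$T$ of order~$n$ and a rational point~$R$ of infinite order. Then there is a hyperelliptic curve over~$\Q$ of genus $2n-1$, with a rational Weierstrass point, whose Jacobian has a rational subgroup $(\Z/n)^3$.
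\end{proposition}

\begin{proof}
Take a Weierstrass equation of~$E$, with origin~$O$, and put
$$
t=\frac{x-x(nR)}{x-x(2nR)}.
$$
This function has degree~$2$, and~$O$ is the only point where it takes the value~$1$. Its zeros and poles are the four points $\pm nR$, $\pm2nR$, and they are simple. For $Q\in\{R,-R,2R\}$, the divisor
$$
(nQ)-(-2nR)-n\bigl((Q)-(-2R)\bigr)
$$
has degree~$0$ and sum~$O$, so it is the divisor of some $g_Q\in\Q(E)$. Let $g_T\in\Q(E)$ have divisor $n(T)-n(O)$. All four functions have order divisible by~$n$ outside~$\Sigma$.

Suppose that $g_T^{e_T}\prod_Qg_Q^{e_Q}$ is an $n$-th power in $\bar\Q(E)$. Its order at the point~$nQ$ shows that $n\mid e_Q$. Then $g_T^{e_T}$ is an $n$-th power, so $e_TT=O$ and $n\mid e_T$. Thus our functions generate $(\Z/n)^4$ modulo $n$-th powers, and $\rank_nM_n(t)^{G_\Q}\ge3$.

Lemma~\ref{lbase}, in which $N=n$, now gives a curve~$\CC'$ with $\rank_nJ'(\Q)[n]\ge3$. It has a map of degree~$2$ to~$\PP^1$, ramified at a rational point. The cover $\CC'\to E$ has degree~$n$, is totally ramified above four points and is unramified elsewhere, so~$\CC'$ has genus $2n-1$.
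\end{proof}

We use two curves in Tate normal form~\cite{Ku76}, on which $T=(0,0)$ has order~$n$.
$$
\begin{array}{c|l|l|l}
n&E&x(iT),\ 0<i<n&R\\ \hline
7&y^2-55xy-448y=x^3-448x^2&0,\ 56,\ 448&(-64,-1024)\\
9&y^2-47xy-624y=x^3-624x^2&0,\ 48,\ 156,\ 624&(-6,90)
\end{array}
$$
By Mazur's theorem~\cite{Ma77}, in both cases~$T$ generates the torsion subgroup of $E(\Q)$. The point~$R$ is not a multiple of~$T$, so it has infinite order, and Proposition~\ref{pell} applies.

To conclude, we quote a counting version of~\eqref{ebgb} due to Kulkarni and Levin \cite[Theorem~1.3]{KL21}. If a hyperelliptic curve of genus~$g$ over~$\Q$, with Jacobian~$J$, has a rational Weierstrass point, then there are $\gg X^{1/(g+1)}/(\log X)^2$ imaginary quadratic fields~$L$ with discriminant less than~$X$ in absolute value and $\rank_n\Clg(L)\ge\rank_nJ(\Q)[n]$. Taking $g=2n-1$ proves Theorem~\ref{thquad}. \qed

\end{document}
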